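\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\E{\mathcal E}
\newcommand\eps{\varepsilon}
\newcommand\cyc{\mathbf t}
\newcommand\Nm{\mathbf N}
\newcommand\ptp{\widehat\otimes}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Definition}[Proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[Proposition]{Remark}
\numberwithin{equation}{section}

\title[Periodic cyclic cohomology of H\"older and Lipschitz algebras]
{Periodic cyclic cohomology of H\"older and Lipschitz algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

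\begin{document}

\begin{abstract}
We determine the periodic cyclic homology and cohomology of the Banach algebras of $C^k$, H\"older and Lipschitz functions on a closed manifold. We begin with a general method which produces homotopies of the cyclic complex from approximate derivations. It shows that H\"older regularity of any positive order gives de Rham theory, exactly as for smooth functions. On the circle, no weaker modulus of continuity does so. We then compute the periodic theory of the Lipschitz algebra of every compact doubling metric space in terms of currents. The method also gives invariance of the periodic theory under H\"older homotopies, and applies to noncommutative tori and to polynomially weighted group algebras.
\end{abstract}

\maketitle

\section{Introduction}

Cyclic cohomology was introduced by Connes~\cite{Co85} as a noncommutative form of de Rham homology. He showed that, for a closed manifold $M$, the periodic cyclic cohomology of $C^\infty(M)$ is the homology of $M$. For the amenable algebra $C(M)$ the answer is quite different: the odd group vanishes and the even group is the space of all measures. This paper concerns the Banach algebras in between, such as $C^k(M)$ and the H\"older and Lipschitz algebras. The main results are Theorem~\ref{manifolds}, which shows that they all have the periodic theory of $C^\infty(M)$, and Theorem~\ref{metric}, which treats every compact doubling metric space. Both come from the general criterion of Theorem~\ref{criterion}.

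Connes' computation was extended to singular sets by Brasselet and Pflaum~\cite{BP} and by Meyer~\cite{Me10}, using Whitney functions, which are still infinitely differentiable. These computations begin with Hochschild homology. That route is not available at finite smoothness, where the homological dimension is infinite~\cite{Kl} and Hochschild cohomology groups can be infinite-dimensional in every positive degree~\cite{Kaw}. Finitely summable Fredholm modules do give cyclic cocycles on H\"older algebras which represent de Rham classes~\cite{Co85,Co94}. On the other hand, Goffeng and Nest~\cite{GN} have found non-trivial cyclic classes on H\"older and Lipschitz algebras which vanish on smooth functions. The problem is whether any class of this second kind survives in the periodic theory. As far as we know it has been open even for $C^1(\T)$. The usual homotopy argument does not apply, since differentiating a flow loses a derivative. Invariance under passage to smooth subalgebras was proved by Puschnigg~\cite{Pu} (see also~\cite{Me07}) for local cyclic cohomology, but that is a different theory, which does not distinguish $C^\infty(M)$ from $C(M)$.

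Our method comes from the work of Gourdeau and White on the Cuntz semigroup algebra~\cite{GW}, which builds on~\cite{GJW}. From a splitting map which is a derivation away from certain bad places, they form an operator $s$ for which $sd+ds$ counts the bad places of a chain, up to cyclic equivalence and simpler terms. Dividing by the count, either directly or through a polynomial in $sd+ds$, gives a bounded homotopy onto chains with no bad places. We take the bad places to be the rough tensor factors of a chain. The point is that the map sending a function to its rough part at scale $\eps$ is a bounded operator which is a derivation up to an error of order $\eps^\gamma$.

Two changes are needed. We have no splitting map, so we use Goodwillie's observation~\cite{Go} that a derivation acts trivially after one application of the periodicity operator. We must also remove the error, which we do by summing over scales, in the manner of Young's integral~\cite{Yo} and the sewing lemma~\cite{FP}. The treatment of smoothing operators as almost multiplicative maps is familiar from~\cite{Pu}.

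Commutativity plays no part in the method. In Section~\ref{s:nc} we apply it to algebras with a group action and to weighted group algebras, and we deduce that the periodic theory is invariant under H\"older homotopies (Corollary~\ref{homotopy}).

\section{Background and definitions}

Algebras are complex and need not be unital. They are Banach algebras, with norms submultiplicative up to a constant, or inverse limits of sequences of Banach algebras. Homomorphisms and cochains are continuous, and no closures are taken in forming homology. Our reference for cyclic theory is~\cite{Lo}.

For $n\ge0$, let $C_n(A)=A^{\ptp(n+1)}$ be the completed projective tensor power; chain spaces of negative degree are zero. For $x=a_0\otimes\cdots\otimes a_n$ put
\begin{align*}
b'x&=\sum_{i=0}^{n-1}(-1)^i a_0\otimes\cdots\otimes a_ia_{i+1}\otimes\cdots\otimes a_n,\\
bx&=b'x+(-1)^n a_na_0\otimes a_1\otimes\cdots\otimes a_{n-1},\\
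\cyc x&=(-1)^n a_n\otimes a_0\otimes\cdots\otimes a_{n-1},
\end{align*}
and let $\Nm=1+\cyc+\cdots+\cyc^n$. Then $b(1-\cyc)=(1-\cyc)b'$ and $b'\Nm=\Nm b$. The subspace $(1-\cyc)C_n(A)=\ker\Nm$ is closed. We write $C^\lambda_n(A)$ for the quotient by it, and $I:C_n(A)\to C_n^\lambda(A)$ for the quotient map. The homology of $(C^\lambda_*(A),b)$ is the \emph{cyclic homology} $HC_*(A)$, and the cohomology of its dual is the \emph{cyclic cohomology} $HC^*(A)$.

We need the periodicity operator at the level of chains.

\begin{Lemma}\label{ST}
There are continuous linear maps $S:C_n^\lambda(A)\to C_{n-2}^\lambda(A)$ and $T:C_n(A)\to C_{n-1}^\lambda(A)$, natural in $A$, such that $S$ is a chain map inducing the periodicity operator and $SI=bT+Tb$.
\end{Lemma}

\begin{proof}
Let $(CC(A),\partial)$ be the total complex of the cyclic bicomplex, whose columns alternate between $b$ and $-b'$ and whose rows alternate between $1-\cyc$ and $\Nm$. Let $\iota$ be the inclusion of the first column, $\sigma$ the shift which deletes the first two columns, and $p:CC(A)\to C^\lambda(A)$ the projection. These are chain maps, with $p\iota=I$ and $\sigma\iota=0$. The augmented rows are contracted by polynomials in $\cyc$. Hence $p$ has a homotopy inverse $q$, with $qp=1+\partial\eta+\eta\partial$, where $q$ and $\eta$ are given in each degree by finite universal formulas in $b$, $b'$ and $\cyc$ (see~\cite{Kas} and \cite[2.1.5]{Lo}). Take $S=p\sigma q$ and $T=p\sigma\eta\iota$.
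\end{proof}

For $i=0,1$, the \emph{periodic cyclic cohomology} is $HP^i(A)=\varinjlim_k HC^{i+2k}(A)$, the limit being taken along $S$. The \emph{periodic cyclic homology} $HP_i(A)$ is the homology of the product total complex $\widehat{CC}(A)$ of the two-sided bicomplex. It lies in a natural exact sequence \cite[\S5.1]{Lo}
\begin{equation}\label{milnor}
0\to{\varprojlim_k}^1 HC_{i+1+2k}(A)\to HP_i(A)\to\varprojlim_k HC_{i+2k}(A)\to0 .
\end{equation}

\begin{Definition}
A homomorphism is an \emph{$HP$-equivalence} if it induces isomorphisms on both $HP_*$ and $HP^*$.
\end{Definition}

We shall use three known results.

\smallskip\noindent
(A) \emph{Smooth homotopy invariance} \cite{Co85,Go,Me07}. For a Banach algebra $E$, the evaluation maps $C^\infty(\T,E)\to E$ all induce the same maps on $HP_*$ and $HP^*$.

\smallskip\noindent
(B) \emph{Excision} \cite{CQ,Cu}. An extension of Banach algebras with a bounded linear section gives natural six-term exact sequences in $HP_*$ and $HP^*$.

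\smallskip\noindent
(C) \emph{Whitney functions.} Let $Y$ be a closed subset of a closed smooth manifold $M$. Let $\E^\infty(Y)$ and $\Omega^*(Y)$ be the quotients of $C^\infty(M)$ and of the de Rham complex of $M$ by the elements vanishing to infinite order on $Y$. Then $f_0\otimes\cdots\otimes f_n\mapsto \frac1{n!}f_0\,df_1\cdots df_n$ identifies the continuous Hochschild homology of $\E^\infty(Y)$ with $\Omega^*(Y)$. This is due to Connes~\cite{Co85} for $Y=M$, and to Meyer~\cite{Me10} in general.

\smallskip
The map in (C) takes Connes' operator $B$ to $d$, so it also gives a quasi-isomorphism of cyclic complexes. So does its transpose, because the dual of an exact complex of Fr\'echet spaces is exact. The dual of $\Omega^*(Y)$ is the complex $\mathcal D_*(Y)$ of currents supported in $Y$. Therefore
\begin{equation}\label{derham}
\begin{aligned}
HP_i(\E^\infty(Y))&\cong\bigoplus_{n\equiv i\ (2)}H^n(\Omega^*(Y)),\\
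HP^i(\E^\infty(Y))&\cong\bigoplus_{n\equiv i\ (2)}H_n(\mathcal D_*(Y)).
\end{aligned}
\end{equation}

Finally, the next lemma lets us pass from finite to infinite smoothness.

\begin{Lemma}\label{limit}
Let $A_\infty$ be the inverse limit of Banach algebras $A_1\leftarrow A_2\leftarrow\cdots$, and suppose that it has dense image in each $A_k$. If all the maps $A_{k+1}\to A_k$ are $HP$-equivalences, then so are the maps $A_\infty\to A_k$.
\end{Lemma}

\begin{proof}
A continuous multilinear form on $A_\infty$ factors uniquely through $A_k$ for all large $k$. Hence $HP^*(A_\infty)=\varinjlim HP^*(A_k)$.

Projective tensor products commute with inverse limits having dense projections, so $\widehat{CC}(A_\infty)=\varprojlim\widehat{CC}(A_k)$. The terms are Fr\'echet spaces and the connecting maps have dense range. The Mittag-Leffler theorem therefore gives an exact sequence of complexes
\[
0\to\widehat{CC}(A_\infty)\to\prod_k\widehat{CC}(A_k)\xrightarrow{1-\text{shift}}\prod_k\widehat{CC}(A_k)\to0 .
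\]
By hypothesis, $1-\text{shift}$ is onto in homology, and its kernel projects isomorphically onto each $HP_*(A_k)$.
\end{proof}

\section{Homotopies from approximate derivations: a general method}\label{s:method}

Throughout this section $B$ is a Banach algebra, $R:B\to B$ is a bounded linear map, and $D=1-R$. One should think of $Ra$ and $Da$ as the smooth and rough parts of $a$. We construct an operator $s$ and compute $sb+bs$.

\begin{Definition}
The \emph{defect} $\df(R)$ is the least constant $\delta$ such that, for all $a,c\in B$,
\[
\|R(ac)-R(a)R(c)\|\le\delta\|a\|\|c\|,\qquad \|D(a)D(c)\|\le\delta\|a\|\|c\|.
\]
\end{Definition}

If the defect is small then $D$ is nearly a derivation, since
\begin{equation}\label{Delta}
\begin{aligned}
\Delta(a,c)&:=D(ac)-D(a)c-aD(c)\\
&\phantom{:}=-\bigl(R(ac)-R(a)R(c)\bigr)-D(a)D(c).
\end{aligned}
\end{equation}

\begin{Definition}\label{def-s}
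For $0\le u\le1$ let $Q_u=1-uD$. On $C_n^\lambda(B)$ define
\[
\Phi=R^{\otimes(n+1)},\qquad
\Lambda=\int_0^1\bigl(D\otimes Q_u^{\otimes n}\bigr)\Nm\,du,\qquad s=T\Lambda .
\]
These map $C_n^\lambda(B)$ to $C_n^\lambda(B)$, $C_n(B)$ and $C_{n-1}^\lambda(B)$ respectively.
\end{Definition}

The maps are well defined because $R^{\otimes(n+1)}$ commutes with $\cyc$ and $\Nm(1-\cyc)=0$.

\begin{remark}
Suppose that $D$ is idempotent, and that each factor of an elementary tensor is either smooth or rough. If there are $k\ge1$ rough factors, then $\Lambda$ rotates each of them to the front with weight $\int_0^1(1-u)^{k-1}du=1/k$. Moreover $\Phi=\prod_{j=1}^{n+1}(1-L/j)$, where $L$ is the operator which counts the rough factors. These are the normalisation and the polynomial of~\cite{GW}. The integral allows us to do without idempotence.
\end{remark}

\begin{Lemma}\label{count}
We have $I\Lambda=1-\Phi$.
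\end{Lemma}

\begin{proof}
Since $I\cyc=I$, we have $I(D\otimes Q_u^{\otimes n})\cyc^i=I\cyc^{-i}(D\otimes Q_u^{\otimes n})\cyc^i$. The conjugated operator has $D$ in one position and $Q_u$ in the others, and each position occurs once as $i$ runs from $0$ to $n$. The sum of these operators is $-\frac{d}{du}Q_u^{\otimes(n+1)}$. Now integrate, using $Q_0=1$ and $Q_1=R$.
\end{proof}

\begin{Lemma}\label{almost}
On $C_n^\lambda(B)$ we have
\[
\|b\Lambda-\Lambda b\|\le4n(n+1)(1+\|D\|)^n\df(R).
\]
\end{Lemma}

\begin{proof}
We may take $n\ge1$. Since $\Nm b=b'\Nm$, the chain $(b\Lambda-\Lambda b)x$ is the integral over $u$ of
\begin{equation}\label{comm}
\bigl(b\,(D\otimes Q_u^{\otimes n})-(D\otimes Q_u^{\otimes(n-1)})\,b'\bigr)z,\qquad z=\Nm x .
\end{equation}
On $a_0\otimes\cdots\otimes a_n$, the last term of $b$ contributes
\[
(-1)^nQ_u(a_n)D(a_0)\otimes Q_ua_1\otimes\cdots\otimes Q_ua_{n-1}.
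\]
This is $W\cyc(a_0\otimes\cdots\otimes a_n)$, where
\[
W(a_0\otimes\cdots\otimes a_n)=Q_u(a_0)D(a_1)\otimes Q_ua_2\otimes\cdots\otimes Q_ua_n .
\]
As $\cyc z=z$, we may replace $W\cyc$ by $W$. So \eqref{comm} is the image of $z$ under the map which takes $a_0\otimes\cdots\otimes a_n$ to
\begin{align*}
&-\xi_u(a_0,a_1)\otimes Q_ua_2\otimes\cdots\otimes Q_ua_n\\
&-\sum_{i=1}^{n-1}(-1)^i Da_0\otimes Q_ua_1\otimes\cdots\otimes\omega_u(a_i,a_{i+1})\otimes\cdots\otimes Q_ua_n,
\end{align*}
where
\begin{align*}
\xi_u(a,c)&=D(ac)-D(a)Q_u(c)-Q_u(a)D(c)=\Delta(a,c)+2uD(a)D(c),\\
\omega_u(a,c)&=Q_u(ac)-Q_u(a)Q_u(c)=-u\Delta(a,c)-u^2D(a)D(c).
\end{align*}
By \eqref{Delta}, both bilinear maps have norm at most $4\df(R)$. There are $n$ terms, and $\|\Nm\|\le n+1$.
\end{proof}

\begin{Proposition}\label{sdds}
We have $sb+bs=S-S\Phi-F$, where $F=T(b\Lambda-\Lambda b)$.
\end{Proposition}

\begin{proof}
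By Lemmas \ref{ST} and \ref{count},
\[
T\Lambda b+bT\Lambda=(Tb+bT)\Lambda-F=SI\Lambda-F=S(1-\Phi)-F.\qedhere
\]
\end{proof}

Thus, at the cost of one application of $S$ and an error bounded by the defect, every factor of a chain can be replaced by its smooth part.

\section{Algebras of finite smoothness}

We now introduce the algebras and their smoothing operators. The letter $C$ denotes constants which do not depend on $\eps$.

\begin{Definition}\label{def-reg}
A family $(R_\eps)_{0<\eps\le1}$ of operators on a Banach algebra is \emph{controlled} if $\|R_\eps\|\le C$ and $\df(R_\eps)\le C\eps^\gamma$ for some $\gamma>0$.

A \emph{regularisation} of a homomorphism $j:A'\to A$ of Banach algebras is a family of linear maps $R_\eps:A\to A'$, $0<\eps\le1$, such that
\begin{enumerate}
\item $\|R_\eps\|\le C\eps^{-\kappa}$ for some $\kappa>0$;
\item $(jR_\eps)$ is controlled on $A$, and $(R_\eps j)$ is controlled on $A'$.
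\end{enumerate}
\end{Definition}

The image of $j$ need not be dense. Most of our controlled families are averages of endomorphisms.

\begin{Lemma}\label{average}
Let $\theta_y$ $(y\in\R^d$, $|y|\le r)$ be endomorphisms of a Banach algebra $B$. Suppose that, for some seminorm $|\cdot|_0$ on $B$ and some $\gamma>0$,
\begin{gather}
\|ac\|\le C(\|a\|\,|c|_0+|a|_0\|c\|),\label{tame}\\
\|\theta_ya\|\le C\|a\|,\qquad |\theta_ya-a|_0\le C|y|^\gamma\|a\|.\notag
\end{gather}
Suppose also that $B$ embeds continuously in a Banach algebra $B_0$, in which the closed unit ball of $B$ is closed and the maps $y\mapsto\theta_ya$ are continuous. If $\varphi$ is a smooth probability density supported in $|y|\le r$, then
\[
R_\eps a=\int\theta_{\eps y}(a)\varphi(y)\,dy
\]
defines a controlled family on $B$.
\end{Lemma}

\begin{proof}
Integrals are taken in $B_0$. An average of elements of a closed ball of $B$ remains in that ball, so $\|R_\eps\|\le C$. Put $v_y=\theta_{\eps y}a-a$ and $w_y=\theta_{\eps y}c-c$. By \eqref{tame}, $\|v_yw_z\|\le C\eps^\gamma\|a\|\|c\|$ for all $y$ and $z$. The estimate of the defect now follows from
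\begin{align*}
D_\eps(a)D_\eps(c)&=\iint v_yw_z\,\varphi(y)\varphi(z)\,dy\,dz,\\
R_\eps(ac)-R_\eps(a)R_\eps(c)&=\int v_yw_y\,\varphi(y)\,dy-D_\eps(a)D_\eps(c).\qedhere
\end{align*}
\end{proof}

Let $M$ be a closed Riemannian manifold. A \emph{modulus} is a continuous, strictly increasing, concave function $\mu$ on $[0,\infty)$ with $\mu(0)=0$. We write $C^\mu(M)$ for the algebra of functions $f$ with finite norm
\[
\|f\|_\infty+\sup_{x\ne y}\frac{|f(x)-f(y)|}{\mu(\dist(x,y))}.
\]

\begin{Definition}\label{def-finite}
The \emph{algebras of finite smoothness} on $M$ are the following, where $k$ is an integer:
\begin{enumerate}
\item $C^k(M)$, for $k\ge1$;
\item $C^{k,\alpha}(M)$, for $k\ge0$ and $0<\alpha\le1$;
\item $W^{k,p}(M)$, for $1<p<\infty$ and $kp>\dim M$;
\item $C^\mu(M)$, where $\mu(t)=O(t^\alpha)$ as $t\to0$ for some $\alpha>0$.
\end{enumerate}
\end{Definition}

Each of these contains some $C^l(M)$ and embeds continuously in some $C^{0,\gamma}(M)$. Each satisfies \eqref{tame} with $|\cdot|_0=\|\cdot\|_\infty$: see \cite[Appendix~A]{Ho} for (1) and (2), and \cite[Chapter~13]{Ta} for (3); for (4) it is immediate. A compact smooth family of diffeomorphisms acts on each of them with uniformly bounded norms.

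\begin{Lemma}\label{reg-manifold}
If $A$ is an algebra of finite smoothness on $M$ and $C^l(M)\subseteq A$, with $l\ge1$, then the inclusion has a regularisation.
\end{Lemma}

\begin{proof}
Embed $M$ in $\R^d$, and let $\pi$ be the projection of a tubular neighbourhood onto $M$. For $|y|\le r$, with $r$ small, $x\mapsto\pi(x+y)$ is a diffeomorphism of $M$. Put $(\theta_yf)(x)=f(\pi(x+y))$. Then $\|\theta_yf-f\|_\infty\le C|y|^\gamma\|f\|_A$. So Lemma~\ref{average} applies to $A$, with $B_0=A$ in cases (1) and (3), $B_0=C^k(M)$ in case (2), and $B_0=C(M)$ in case (4). It applies to $C^l(M)$ too, with the same operators $R_\eps$. Finally,
\[
R_\eps f(x)=\eps^{-d}\int f(\pi(z))\,\varphi\bigl((z-x)/\eps\bigr)\,dz,
\]
so $\|R_\eps f\|_{C^l}\le C\eps^{-l}\|f\|_\infty$.
\end{proof}

For a compact metric space $X$ and $0<\alpha\le1$, let $\Lip_\alpha X$ be the Banach algebra of $\alpha$-H\"older functions on $X$. It satisfies \eqref{tame} with the supremum norm as $|\cdot|_0$. Recall that $X$ is \emph{doubling} if every ball can be covered by a bounded number of balls of half the radius.

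\begin{Lemma}\label{reg-metric}
If $X$ is compact and doubling, then the inclusion of $\Lip_1X$ in $\Lip_\alpha X$ has a regularisation.
\end{Lemma}

\begin{proof}
Let $\{x_i\}$ be a maximal $\eps$-separated set. Put
\[
\psi_i=\max\bigl(0,\,2-\dist(\cdot,x_i)/\eps\bigr),\qquad \phi_i=\psi_i\Big/\sum_l\psi_l .
\]
We have $\sum_l\psi_l\ge1$, and by doubling only a bounded number of the $\psi_i$ are non-zero at any point. Hence $\sum_i|\phi_i(x)-\phi_i(y)|\le C\dist(x,y)/\eps$. Define $R_\eps f=\sum_if(x_i)\phi_i$. Then $\|R_\eps f\|_{\Lip_1}\le C\eps^{-1}\|f\|_\infty$.

Let $f$ and $g$ lie in the unit ball of $\Lip_\beta X$, where $\beta$ is $\alpha$ or $1$, and put $\omega=R_\eps(fg)-R_\eps(f)R_\eps(g)$. Fix $x$, and let $\rho=\dist(x,y)\le\eps$. Subtracting constants from $f$ and $g$ does not alter $D_\eps f$, $\omega$, or differences of values of $R_\eps f$. So we may suppose that $f(x)=g(x)=0$. Then $|f(x_i)|$ and $|g(x_i)|$ are at most $(3\eps)^\beta$ whenever $\phi_i$ is non-zero at $x$ or at $y$. It follows that
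\begin{align*}
|D_\eps f(x)|&\le C\eps^\beta,&|R_\eps f(x)-R_\eps f(y)|&\le C\eps^{\beta-1}\rho\le C\rho^\beta,\\
|\omega(x)|&\le C\eps^{2\beta},&|\omega(x)-\omega(y)|&\le C\eps^{2\beta-1}\rho\le C\eps^\beta\rho^\beta .
\end{align*}
For points at distance greater than $\eps$ we use the two bounds on the left. Thus $\|D_\eps f\|\le C$ and $\|\omega\|\le C\eps^\beta$ in $\Lip_\beta X$. Lastly, $\|D_\eps(f)D_\eps(g)\|\le C\eps^\beta$ by \eqref{tame}.
\end{proof}

We also need to regularise functions which vanish on a given set. For a non-empty closed subset $Y$ of the flat torus $\T^d$, let $J$ be the ideal of functions in $\Lip_1\T^d$ which vanish on $Y$. For $k\ge1$, let $J_k$ be the ideal of functions in $C^k(\T^d)$ whose derivatives of order at most $k$ vanish on $Y$.

\begin{Lemma}\label{reg-ideal}
The inclusion of $J_k$ in $J$ has a regularisation.
\end{Lemma}

\begin{proof}
Let $M_\eps$ be the average of translations given by Lemma~\ref{average}, with $r=1$. This family is controlled on both $C^k(\T^d)$ and $\Lip_1\T^d$. Let $\chi=\chi_\eps$ be the mollification at scale $\eps$ of the indicator function of $\{x:\dist(x,Y)\ge3\eps\}$. Then $\chi=0$ at distance less than $2\eps$ from $Y$, $\chi=1$ at distance at least $4\eps$, and $|\partial^\beta\chi|\le C_\beta\eps^{-|\beta|}$. Define $R_\eps f=M_\eps(\chi f)$. This function is smooth and vanishes near $Y$, and $\|R_\eps f\|_{C^k}\le C\eps^{-k}\|f\|_\infty$.

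Let $f$ and $g$ lie in the unit ball of $J_k$. Taylor's formula gives $|\partial^\beta f(x)|\le C\dist(x,Y)^{k-|\beta|}$ for $|\beta|\le k$, and likewise for $g$. By Leibniz' rule,
\[
\|\chi f\|\le C,\qquad\|(1-\chi)f\|_\infty\le C\eps,\qquad\|(\chi-\chi^2)fg\|\le C\eps .
\]
Hence $\|R_\eps f\|\le C$ and $\|D_\eps f\|_\infty\le C\eps$, so that $\|D_\eps(f)D_\eps(g)\|\le C\eps$ by \eqref{tame}. Also
\begin{multline*}
R_\eps(fg)-R_\eps(f)R_\eps(g)=M_\eps\bigl((\chi-\chi^2)fg\bigr)\\
+\bigl(M_\eps(\chi f\cdot\chi g)-M_\eps(\chi f)M_\eps(\chi g)\bigr),
\end{multline*}
and both terms have norm at most $C\eps$. The same argument applies to $J$, with $k=1$ and derivatives taken almost everywhere.
\end{proof}

\section{Construction of a homotopy in relative cyclic cohomology}

In this section $j:A'\to A$ is a homomorphism of Banach algebras with a regularisation $(R_\eps)$. We take the same exponent $\gamma$ for both algebras, and we also write $j$ for the induced map of chains. The relative cyclic theory is computed by the cone
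\[
K_n=C_n^\lambda(A)\oplus C_{n-1}^\lambda(A'),\qquad\partial(x,y)=(bx+jy,\,-by).
\]
This is a complex of Banach spaces, and $S(x,y)=(Sx,Sy)$ is a chain map. We call an operator on $K$ \emph{triangular} if it has the form $(x,y)\mapsto(Ux,\,Vx+U'y)$. Its \emph{diagonal entries} are $U$ and $U'$, and its \emph{corner entry} is $V$.

\subsection{The first reduction}
We use the general method to replace $S$ by a homotopic map with small diagonal entries.

\begin{Theorem}\label{first}
For $0<\eps\le1$ there is a triangular operator $h_\eps:K_n\to K_{n-1}$ such that the chain map
\[
E_\eps=S-(\partial h_\eps+h_\eps\partial)
\]
is triangular. Moreover, there are constants $C_n$ such that, on $K_n$,
\begin{enumerate}
\item the diagonal entries of $E_\eps$ have norm at most $C_n\eps^\gamma$;
\item the diagonal entries of $h_\eps$ have norm at most $C_n$;
\item both corner entries have norm at most $C_n\eps^{-\kappa(n+1)}$.
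\end{enumerate}
\end{Theorem}

\begin{proof}
Form the operators $\Phi$, $s$ and $F$ of Section~\ref{s:method}, from $jR_\eps$ on $A$ and from $R_\eps j$ on $A'$. They commute with $j$, because $j(R_\eps j)=(jR_\eps)j$ and $T$ is natural. Let $\Psi=R_\eps^{\otimes(n+1)}:C_n^\lambda(A)\to C_n^\lambda(A')$, so that $\Phi=j\Psi$ on $C^\lambda(A)$ and $\Phi=\Psi j$ on $C^\lambda(A')$. Define
\[
h_\eps(x,y)=(sx,\;S\Psi x-sy).
\]
Then
\begin{align*}
\partial h_\eps(x,y)&=(bsx+S\Phi x-jsy,\;-Sb\Psi x+bsy),\\
h_\eps\partial(x,y)&=(sbx+sjy,\;S\Psi bx+S\Phi y+sby).
\end{align*}
Adding these and using Proposition~\ref{sdds}, we find that
\[
E_\eps(x,y)=\bigl(Fx,\;S(b\Psi-\Psi b)x+Fy\bigr).
\]
Now (1) follows from Lemma~\ref{almost}, (2) from Definition~\ref{def-s}, and (3) from $\|R_\eps\|\le C\eps^{-\kappa}$.
\end{proof}

\subsection{The second reduction}
The corner entry of $E_\eps$ is large, but it can occur only once in a product of triangular operators. A long product of the maps $E_\eps$ should therefore be small. The difficulty is that the bound for the corner entry worsens with the degree, and a long product starts in a high degree. We overcome this by giving each factor its own scale.

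\begin{Theorem}\label{second}
For every $m\ge0$ there are $k\ge1$ and bounded linear maps $H:K_{m+2k}\to K_{m+1}$ and $H:K_{m+2k-1}\to K_m$ such that
\[
S^k=\partial H+H\partial\qquad\text{on }K_{m+2k}.
\]
\end{Theorem}

\begin{proof}
Put $c_i=1/(\kappa(m+2i+2))$ for $i\ge1$. This sequence is decreasing and its sum diverges, so we may choose $k$ with
\begin{equation}\label{choice}
\gamma(c_3+c_4+\cdots+c_k)\ge2 .
\end{equation}
For $1\le i\le k$ and integers $\nu\ge0$, let $h^i_\nu$ and $E^i_\nu$ be the operators of Theorem~\ref{first} at the scale $\eps=2^{-\nu c_i}$. On $K_q$ with $q\le m+2i+1$, they obey the following bounds, where $C$ does not depend on $\nu$:
\begin{itemize}
\item the diagonal entries of $E^i_\nu$ have norm at most $C2^{-\nu\gamma c_i}$;
\item the diagonal entries of $h^i_\nu$ have norm at most $C$;
\item the corner entries have norm at most $C2^\nu$.
\end{itemize}
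Set also $h^i_{-1}=0$ and $E^i_{-1}=S$. For $\nu\ge-1$ define
\begin{align*}
\Pi_\nu&=E^1_\nu E^2_\nu\cdots E^k_\nu,\\
G_\nu&=\sum_{i=1}^kE^1_{\nu+1}\cdots E^{i-1}_{\nu+1}\,(h^i_{\nu+1}-h^i_\nu)\,E^{i+1}_\nu\cdots E^k_\nu .
\end{align*}
Each $E^i_\nu$ commutes with $\partial$, and
\[
E^i_\nu-E^i_{\nu+1}=\partial(h^i_{\nu+1}-h^i_\nu)+(h^i_{\nu+1}-h^i_\nu)\partial .
\]
Changing one factor at a time, we obtain
\begin{equation}\label{telescope}
\Pi_\nu-\Pi_{\nu+1}=\partial G_\nu+G_\nu\partial .
\end{equation}

We estimate $\Pi_\nu$ and $G_\nu$ on $K_{m+2k}$ and $K_{m+2k-1}$, for $\nu\ge0$. In each of the products, the $l$th factor from the left acts in degree at most $m+2l+1$, so the bounds above apply. An entry of a product of $k$ triangular operators is a sum of at most $k$ products of entries, each containing at most one corner entry. In our case at most one further factor is an entry of $h^i_{\nu+1}-h^i_\nu$. All the remaining factors are diagonal entries of the maps $E^l_\nu$ or $E^l_{\nu+1}$. Omitting any two of $c_1,\dots,c_k$ leaves a sum of at least $c_3+\cdots+c_k$. By \eqref{choice},
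\[
\|\Pi_\nu\|+\|G_\nu\|\le C\,2^\nu\,2^{-2\nu}=C2^{-\nu}.
\]
Thus $H=\sum_{\nu\ge-1}G_\nu$ converges in operator norm, and $\Pi_\nu\to0$. Since $\Pi_{-1}=S^k$, summing \eqref{telescope} gives the result.
\end{proof}

\begin{Theorem}\label{criterion}
A homomorphism of Banach algebras which has a regularisation is an $HP$-equivalence.
\end{Theorem}

\begin{proof}
By Theorem~\ref{second}, for each $m$ there is a $k$ such that $S^k$ induces the zero maps $H^m(K)\to H^{m+2k}(K)$ and $H_{m+2k}(K)\to H_m(K)$. The long exact sequences of the cone commute with $S$. Direct limits are exact, so $j$ induces an isomorphism on $HP^*$.

In homology, consider the map of towers $HC_{i+2k}(A')\to HC_{i+2k}(A)$. Its kernel is a quotient of $H_{i+1+2k}(K)$, and its cokernel embeds in $H_{i+2k}(K)$. In each of these two towers, every term receives the zero map from some later term. So their $\varprojlim$ and $\varprojlim^1$ vanish. Hence $j$ induces isomorphisms on the outer terms of \eqref{milnor}, and therefore on $HP_*$.
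\end{proof}

\section{Cohomology of the H\"older and Lipschitz algebras}

We start with manifolds.

\begin{Theorem}\label{manifolds}
Let $M$ be a closed smooth manifold and let $A$ be any algebra of finite smoothness on $M$, as in Definition~\ref{def-finite}. Then the inclusion $C^\infty(M)\to A$ is an $HP$-equivalence. Hence
\[
HP^i(A)\cong\bigoplus_{n\equiv i\ (2)}H_n(M;\C),\qquad HP_i(A)\cong\bigoplus_{n\equiv i\ (2)}H^n(M;\C).
\]
\end{Theorem}

\begin{proof}
By Lemma~\ref{reg-manifold} and Theorem~\ref{criterion}, the inclusions $C^{l+1}(M)\to C^l(M)$ are $HP$-equivalences for $l\ge1$, and so is $C^l(M)\to A$ for large $l$. By Lemma~\ref{limit}, so is $C^\infty(M)\to C^l(M)$. Now apply \eqref{derham} with $Y=M$.
\end{proof}

In particular, a cyclic class on $A$ which vanishes on $C^\infty(M)$ is killed by a power of $S$. This applies to the cyclic classes of~\cite{GN}. Next we show that the H\"older condition cannot be weakened.

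\begin{Proposition}\label{sharp}
Let $\mu$ be a modulus. The inclusion $C^\infty(\T)\to C^\mu(\T)$ is an $HP$-equivalence if and only if $\mu(t)=O(t^\alpha)$ as $t\to0$, for some $\alpha>0$.
\end{Proposition}

\begin{proof}
Sufficiency is part of Theorem~\ref{manifolds}. Conversely, suppose that the fundamental class in $HP^1(C^\infty(\T))$ is the restriction of the class of a cyclic cocycle $\phi$ on $C^\mu(\T)$, of odd degree $n$. The pairing with invertible elements depends only on the periodic class \cite[Part~II]{Co85}. So there is $c\ne0$ such that, for $u=z^m$ and all $m\ge1$,
\[
\phi(u^{-1}-1,\,u-1,\,\dots,\,u^{-1}-1,\,u-1)=cm .
\]
By concavity of $\mu$ we have $\|u^{\pm1}-1\|\le C/\mu(1/m)$. Therefore $m\le C\mu(1/m)^{-(n+1)}$, and $\mu(t)=O(t^{1/(n+1)})$.
\end{proof}

We turn to metric spaces. By Assouad's theorem~\cite{As}, if $X$ is doubling and $0<\beta<1$, then $(X,\dist^\beta)$ has a bi-Lipschitz embedding in some $\R^d$. The next result therefore covers every compact doubling space.

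\begin{Theorem}\label{metric}
Let $X$ be a non-empty compact doubling metric space. Let $Y\subset\R^d$ be a bi-Lipschitz copy of $(X,\dist^\beta)$, for some $0<\beta\le1$. Then, for every $0<\alpha\le1$,
\begin{align*}
HP^i(\Lip_\alpha X)&\cong\bigoplus_{n\equiv i\ (2)}H_n(\mathcal D_*(Y)),\\
HP_i(\Lip_\alpha X)&\cong\bigoplus_{n\equiv i\ (2)}H^n(\Omega^*(Y)).
\end{align*}
Here $\mathcal D_*(Y)$ is the complex of currents on $\R^d$ supported in $Y$, and $\Omega^*(Y)$ is the complex of Whitney forms on $Y$.
\end{Theorem}

\begin{proof}
By Lemma~\ref{reg-metric} and Theorem~\ref{criterion}, the periodic groups of $\Lip_\alpha X$ do not depend on $\alpha$. Since $\Lip_\beta X\cong\Lip_1Y$, it is enough to consider the latter algebra.

After rescaling, regard $Y$ as a subset of a small cube in $\T^d$. Put $\E^k(Y)=C^k(\T^d)/J_k$ for $k\ge1$. We have a morphism of extensions
\[
\begin{array}{ccccccccc}
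0&\to&J_k&\to&C^k(\T^d)&\to&\E^k(Y)&\to&0\phantom{.}\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&J&\to&\Lip_1\T^d&\to&\Lip_1Y&\to&0.
\end{array}
\]
Whitney's extension theorem gives bounded linear sections for both rows, and shows that $\E^\infty(Y)=\varprojlim\E^k(Y)$; see \cite[Chapter~I]{Ma} and \cite[Chapter~VI]{St}.

The first two vertical maps are $HP$-equivalences, by Lemmas \ref{reg-ideal} and \ref{reg-manifold} and Theorem~\ref{criterion}. By (B) and the five lemma, so is the third. It follows that each map $\E^{k+1}(Y)\to\E^k(Y)$ is an $HP$-equivalence. The image of $\E^\infty(Y)$ in $\E^k(Y)$ is dense, so Lemma~\ref{limit} shows that $\E^\infty(Y)\to\Lip_1Y$ is an $HP$-equivalence. The result now follows from \eqref{derham}.
\end{proof}

\begin{remark}
If $Y$ is subanalytic, then $H^*(\Omega^*(Y))$ is its singular cohomology~\cite{BP}. So for compact subanalytic sets, and in particular for finite polyhedra, $HP_*(\Lip_\alpha Y)$ is singular cohomology graded by parity.
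\end{remark}

\section{Group actions and weighted group algebras}\label{s:nc}

Let $\theta$ be a strongly continuous action of $\R^d$ on a Banach algebra $B$ by isometric automorphisms. For $0\le k\le\infty$, let $B^{(k)}$ be the algebra of elements whose orbit maps are of class $C^k$. For $0<\alpha\le1$, let $B_{[\alpha]}$ be the algebra of elements with finite norm
\[
\|a\|+\sup_{y\ne0}|y|^{-\alpha}\|\theta_ya-a\| .
\]

\begin{Theorem}\label{action}
The inclusions of $B^{(\infty)}$ in $B^{(k)}$, for $k\ge1$, and in $B_{[\alpha]}$, for $0<\alpha\le1$, are $HP$-equivalences.
\end{Theorem}

\begin{proof}
Lemma~\ref{average} applies to $B_{[\alpha]}$, with $|\cdot|_0$ the norm of $B$ and $B_0=B$. By Leibniz' rule it applies to $B^{(k)}$, with $|\cdot|_0$ the norm of $B^{(k-1)}$ and $B_0=B^{(k)}$. Differentiating $\varphi$ shows that $R_\eps:B\to B^{(k)}$ has norm at most $C\eps^{-k}$. So the inclusions $B^{(k+1)}\to B^{(k)}$ and $B^{(1)}\to B_{[\alpha]}$ have regularisations. As $B^{(\infty)}$ is dense in each $B^{(k)}$, Theorem~\ref{criterion} and Lemma~\ref{limit} complete the proof.
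\end{proof}

For example, the $C^k$ and H\"older versions of a noncommutative $d$-torus have the periodic cyclic cohomology of the smooth version. This has dimension $2^{d-1}$ in each parity~\cite{Co85,Ne}. We also obtain a stronger form of (A).

\begin{Corollary}\label{homotopy}
Let $f_t:A\to E$, $0\le t\le1$, be homomorphisms of Banach algebras with $\|f_t-f_{t'}\|\le C|t-t'|^\alpha$, for some $0<\alpha\le1$. Then $f_0$ and $f_1$ induce the same maps on $HP_*$ and $HP^*$.
\end{Corollary}

\begin{proof}
Let $\R$ act on $B=C(\R/2\Z,E)$ by translation. Sending $a$ to the function $t\mapsto f_{|t|}(a)$, $-1\le t\le1$, gives a homomorphism $A\to B_{[\alpha]}$. Its composites with the evaluations at $0$ and $1$ are $f_0$ and $f_1$. By (A), the two evaluations induce the same maps in the periodic theory of $B^{(\infty)}$. By Theorem~\ref{action}, they do so for $B_{[\alpha]}$.
\end{proof}

Finally we consider convolution algebras, the setting of~\cite{GW}. Here $D_\eps$ is multiplication by a truncated length function. Let $G$ be a discrete group, and let $\ell:G\to[0,\infty)$ satisfy $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\le\ell(g)+\ell(h)$. Write $\ell^1_\alpha(G)$ for the $\ell^1$-algebra with weight $w_\alpha=(1+\ell)^\alpha$, and $\ell^1_\infty(G)$ for the intersection of these algebras.

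\begin{Theorem}\label{weighted}
For every $\alpha>0$, the inclusion $\ell^1_\infty(G)\to\ell^1_\alpha(G)$ is an $HP$-equivalence.
\end{Theorem}

\begin{proof}
Let $D_\eps$ be pointwise multiplication by $m=\min(1,\eps\ell)$, and let $R_\eps=1-D_\eps$. For $\beta\ge\alpha$, the map $R_\eps$ is a contraction on $\ell^1_\beta(G)$. It maps $\ell^1_\alpha(G)$ to $\ell^1_\beta(G)$ with norm at most $(2/\eps)^{\beta-\alpha}$.

It suffices to estimate the defect on point masses at $g$ and $h$. Let $r=\min(\ell(g),\ell(h))$ and $\gamma=\min(\alpha,1)$. Both $|m(gh)-m(g)-m(h)|$ and $m(g)m(h)$ are at most
\[
2\min(1,\eps r)\le2\eps^\gamma(1+r)^\beta .
\]
On the other hand, $w_\beta(gh)\le2^\beta(1+r)^{-\beta}w_\beta(g)w_\beta(h)$. By \eqref{Delta}, the defect of $R_\eps$ on $\ell^1_\beta(G)$ is at most $C\eps^\gamma$. So the inclusion $\ell^1_\beta(G)\to\ell^1_\alpha(G)$ has a regularisation whenever $\beta>\alpha>0$. Apply Theorem~\ref{criterion} and Lemma~\ref{limit}.
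\end{proof}

For $G=\Z^d$ with its word length we have $\ell^1_\infty(G)=C^\infty(\T^d)$. So the periodic cyclic cohomology of the Beurling algebra $\ell^1_\alpha(\Z^d)$ is the homology of $\T^d$, however small $\alpha>0$ may be. This fails for $\alpha=0$, when the algebra is amenable.

\section{Conclusion}

Our results concern the periodic theory, and they do not determine the individual groups $HC^n$. Those groups depend on the degree of smoothness, as is clear already from $HC^0(A)$, which for commutative $A$ is the whole dual space. Theorem~\ref{second} shows that each difference is removed by a finite power of $S$, but the power it gives grows with the degree. It would be interesting to find the best one.

Two natural classes of algebras remain outside the method. The first consists of the Lipschitz algebras of spaces which are not doubling, where the partitions of unity of Lemma~\ref{reg-metric} need not have bounded multiplicity. The second consists of the critical algebras, such as $W^{1,d}(M)\cap C(M)$ with $d=\dim M\ge2$. For these the rough part of a function is not uniformly small, so the estimate of the defect in Lemma~\ref{average} is not available.

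\end{document}
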